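\documentclass[12pt,a4paper]{article}
\usepackage{amsfonts,amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\qed}{\textbf{QED}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\m}{\mathsf{m}}
\newcommand{\nn}{\mathsf{n}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}

\title{Resonant Klein-Gordon Equations in $2$ space dimensions, with solutions
concentrating on arbitrary expanding curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the fully coupled Klein-Gordon system with masses $m$ and $2m$ in $2$
space dimensions fails to be asymptotically complete below any positive energy, even if
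solitons and breathers are admitted as asymptotic states. For every closed real analytic
curve in the disc of velocities we construct Schwartz solutions, of arbitrarily small
energy, which decay exactly like $t^{-2/3}$ and whose energy concentrates along the
dilated curve. No symmetry is assumed.
\end{abstract}

\section{Introduction}
This article deals with the large time behavior of two real fields in $2$ space
dimensions whose masses are in resonance:
\begin{equation}\label{kg}
(\square+m^2)\varphi_1=F_1(\varphi),\qquad(\square+(2m)^2)\varphi_2=F_2(\varphi).
\end{equation}
Here $m>0$, $(t,x)\in\R\times\R^2$, $\square=\pa_t^2-\Delta$, and $F$ is a real
polynomial map without constant or linear terms. Two quadratic terms are resonant, namely
$\varphi_1\varphi_2$ in $F_1$ and $\varphi_1^2$ in $F_2$. Taflin \cite{T07} studied the
two systems in which $F$ consists of just one of them. He constructed modified wave
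operators which linearize the action of the Poincar\'e group, and left asymptotic
completeness open for the harder of the two. We suppose that both terms are present, with
the same sign:
\begin{equation}\label{sign}
\pa_1\pa_2F_1(0)\;\pa_1^2F_2(0)>0.
\end{equation}
This holds for every Lagrangian system (\ref{kg}) with a non-zero resonant term. The basic
example is the Yukawa interaction $F=(\varphi_1\varphi_2,\varphi_1^2/2)$.

Data which are small in \emph{weighted} spaces have been much studied. They scatter for a
single mass \cite{ST93} and under a null condition \cite{DFX,KOS}. Under (\ref{sign}),
small compactly supported data give solutions which decay like $t^{-1}$ \cite{KS}. For the
corresponding Schr\"odinger system their modified scattering is described in \cite{MU}.
The remaining question is whether such long range radiation, together with localized
objects, accounts for all solutions, at least at small energy. We show that it does not.

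1) Let any closed real analytic curve without self-intersections be given in the open unit
disc of velocities. We construct (Theorem \ref{th1}) Schwartz solutions of arbitrarily
small energy which, at time $t$, live in a band of width $t^{1/3}$ around the curve dilated
by $t$. Across the band they have the shape of a one dimensional soliton of amplitude
$t^{-2/3}$. The exponent $2/3$ is familiar from formal work on cylindrical solitons
\cite{MV}. The closest rigorous construction in the literature known to us is that of
Merle, Rapha\"el and Szeftel \cite{MRS}, of radial collapsing rings for the supercritical
Schr\"odinger equation. Stationary solutions concentrating on curves are found in
\cite{DKW}. There the curve has to satisfy a differential equation, whereas here it is free.

2) These solutions tend to zero uniformly, but they are not sums of radiation and
localized waves, even along a sequence of times (Theorem \ref{th2}). Radiation has an
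absolutely continuous distribution of asymptotic velocities and a soliton has an atomic one.
Ours is \emph{singular continuous}. So (\ref{kg}) has a third scattering channel, indexed
by an infinite dimensional Lorentz invariant family of curves, and soliton resolution (see
\cite{Tao}) fails as a statement about all bounded solutions. The counterexample of
\cite{CHS}, for the energy critical wave equation, is of another kind: a localized core
keeps changing its shape. We do not claim that our solutions are stable, and we say nothing
about generic data.

We next fix notation. After a scaling of the variables and of the fields, $m=1$ and both
factors in (\ref{sign}) equal $1$. We put $\m=\mathrm{diag}(1,2)$, denote by $F^{(2)}$ the
quadratic part of $F$, and let
\begin{equation}\label{Q}
\cN(B)=(\bar B_1B_2,\tfrac12B_1^2),\qquad(\m^2-\pa_y^2)Q=\cN(Q),\qquad
\Psi_0(\theta,y)=2\cos(\m\theta)\,Q(y).
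\end{equation}
Here $Q:\R\to\R^2$ is the even positive solution given by Lemma \ref{lmQ}.

Let $\mathbb H\subset\R^{1+2}$ be the hyperboloid of future unit time-like vectors. The map
$u\mapsto(u^1,u^2)/u^0$ identifies it with the disc of velocities. Let
$\Gamma\subset\mathbb H$ be a non-empty finite disjoint union of simple closed real
analytic curves. We parametrize each of them by hyperbolic arc length,
$\sigma\mapsto u(\sigma)$. If $\nn(\sigma)$ is a unit normal to $\Gamma$ in $\mathbb H$, then
$\nn'=ku'$, where $k(\sigma)$ is the curvature. For a small fixed $\delta\le1/4$,
\[
(t,x)=s\,u(\sigma)+r\,\nn(\sigma),\qquad s>0,\quad|r|\le2\delta s,
\]
defines coordinates near the cone over $\Gamma$, in which $s$ is comparable to $t$. The
metric is $ds^2-dr^2-J^2d\sigma^2$ with $J=s+kr$, so
\begin{equation}\label{box}
\square=\pa_s^2-\pa_r^2+J^{-1}(\pa_s-k\pa_r)-(J^{-1}\pa_\sigma)^2.
\end{equation}
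We take $\delta$ so small that $\delta|k|\le1/8$ on a complex neighborhood of the real
axis. For a parameter $0<\nu\le1$ we define
\begin{equation}\label{var}
\tau=(\nu^2s)^{1/3},\quad\ep=\frac1\tau,\quad\la=\Big(\frac\nu s\Big)^{1/3}=\nu\ep,\quad
y=\la r,\quad\theta=s-\tfrac32\tau.
\end{equation}
Then $1/s=\la^2\ep$ and $d\tau/ds=\la^2/3$. Let $\chi$ be an even cut-off of Gevrey class
$2$, with $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put
$\chi_0=\chi(r/\delta s)$ and $\chi_1=\chi(2r/\delta s)$. The asymptotic state attached to
$(\Gamma,\nu)$ is
\begin{equation}\label{state}
\varphi^\Gamma=\chi_1\,\la^2\,\Psi_0(\theta,y-\eta_0(\sigma)),\qquad
\eta_0=\frac{9\|Q'\|_{L^2}^2}{2\|\m Q\|_{L^2}^2}\,\nu k.
\end{equation}
It has amplitude $\la^2$, width $1/\la$ and length of order $s$. Its energy is thus of
order $\la^3s=\nu$.

The main difficulty is that line solitons are unstable under perturbations which vary
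along the line \cite{ZR}, and for general $\Gamma$ no symmetry excludes them. We must
allow errors to be amplified by $e^{A\tau}$, with a constant $A$ which is not small. An
approximate solution with error $O(t^{-\infty})$ is then of no use. We reach the required
accuracy in two steps. Truncation of a divergent expansion gives an error $e^{-3c\tau}$,
with $c$ small. We then solve exactly a modified equation, from which the strongly unstable
tangential frequencies have been removed. Two weighted estimates show that, for small
$\nu$, the modification is felt only at the level $e^{-A\tau}$.

Several ingredients are classical. The modulated expansion and the integration backwards
in time follow the pattern of \cite{MRS}. Exponential accuracy by truncation goes back, in
averaging theory, to \cite{N}. We also use the normal form of \cite{Sh} and the coercivity
argument of \cite{W}.

\section{Main Results}
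\begin{theorem}\label{th1}
For every $\Gamma$ as above there is $\nu_0>0$ such that, for $0<\nu\le\nu_0$, equation
(\ref{kg}) has a solution $\varphi\in C^\infty([t_0,\infty[\,,S(\R^2,\R^2))$, for some $t_0$,
which satisfies
\begin{equation}\label{main}
\sup_{t\ge t_0}\Big(t^{1/3}\|\pa_{t,x}^\alpha(\varphi-\varphi^\Gamma)(t)\|_{L^2}
+t\,\|\pa_{t,x}^\alpha(\varphi-\varphi^\Gamma)(t)\|_{L^\infty}\Big)<\infty
\end{equation}
for all multi-indices $\alpha$. If $F$ is a gradient, $\varphi$ extends to a solution in
$C^\infty(\R,S(\R^2,\R^2))$.
\end{theorem}

\begin{theorem}\label{th2}
The solutions of Theorem \ref{th1} have the following properties.\\
i) $\limsup_{t\to\infty}\|\pa^\alpha\varphi(t)\|_{L^2}\le C_\alpha\sqrt\nu$, with $C_\alpha$
independent of $\nu$. For large $t$, the quantity $t^{2/3}\|\varphi(t)\|_{L^\infty}$ lies
between two positive constants.\\
ii) As $t\to\infty$, the images under $x\mapsto x/t$ of the measures $|\varphi|^2dx$ and
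$\frac12(|\pa_{t,x}\varphi|^2+|\m\varphi|^2)dx$ converge weakly to the images under
$\sigma\mapsto(u^1,u^2)/u^0$ of
\[
2\nu\|Q\|_{L^2}^2\,\frac{d\sigma}{u^0}\qquad\text{and}\qquad
2\nu\|\m Q\|_{L^2}^2\,u^0d\sigma.
\]
iii) There is no sequence $t_n\to\infty$ along which
$\varphi(t_n)=f_n+f_{1,n}+\dots+f_{I,n}+o(1)$ in $L^2$, where the functions
$v\mapsto t_n^2|f_n(t_nv)|^2$ are uniformly integrable and each $f_{i,n}$ is supported in
a disc of radius $o(t_n)$.
\end{theorem}
In (iii), $f_n$ can be any free wave of finite energy, or any modified wave bounded by
$t^{-1}f(x/t)$ with $f\in L^2$. The $f_{i,n}$ cover solitons and breathers moving along
arbitrary paths.

Three lemmas prepare the proofs. The components of $\Gamma$ have disjoint tubes, so in the
lemmas we take $\Gamma$ connected. Constants $C$ do not depend on $\nu$ or $s$. All
statements are for $s\ge s_0$, where $s_0$ may depend on $\nu$, and $o(1)$ refers to
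$s\to\infty$. We denote by $Y_\rho$ the space of functions $f(y,\sigma)$, periodic in
$\sigma$ and holomorphic for $|\Im y|,|\Im\sigma|<\rho$, with finite norm
$\|f\|_\rho=\sup e^{\rho|\Re y|}|f|$. The first lemma is proved in \S\ref{formal}.

\begin{lemma}\label{lm1}
There exist $c,\rho>0$, independent of $\nu$, and for small $\nu$ a real smooth function
$\varphi^0(s,r,\sigma)$, defined for all $r\in\R$, with the following properties. If
$R^0=(\square+\m^2)\varphi^0-F(\varphi^0)$ then, as functions of $(y,\sigma)$,
\begin{equation}\label{app1}
\|\la^{-2}\varphi^0-\Psi_0(\theta,y)\|_\rho\le C(\nu+\ep),\qquad
\|(J/s)^3R^0\|_\rho\le Ce^{-3c\tau}.
\end{equation}
For real arguments and all $\alpha$,
\begin{equation}\label{app2}
\big|\pa^\alpha_{s,r,\sigma}\big(\varphi^0-\la^2\Psi_0(\theta,y-\eta_0)\big)\big|
\le C_\alpha\la^2\ep\,e^{-\rho|y|}.
\end{equation}
\end{lemma}

Let $\Pi_s$ be the projection on the frequencies $|n|\le\tau^{3/2}$ in $\sigma$. The
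modified equation, posed for $r\in\R$, is
\begin{gather}
(\pa_s^2-\pa_r^2+\m^2+\mathcal K)w=F(\varphi^0+w)-F(\varphi^0)-\chi_0R^0,\label{model}\\
\mathcal K=\chi_0J^{-1}(\pa_s-k\pa_r)-\chi_0(J^{-1}\pa_\sigma)^2\Pi_s.\notag
\end{gather}
With $D=-i\pa_r$ and $\omega=(\m^2+D^2)^{1/2}$ we put
$a=\frac12(w+(i\omega)^{-1}\pa_sw)$. Then $w=a+\bar a$, $\pa_sw=i\omega(a-\bar a)$, and the
equation $(\pa_s^2+\omega^2)w=G$ reads $\pa_sa=i\omega a+(2i\omega)^{-1}G$.

Let $\cH$ be the Hilbert space of real periodic functions of $\sigma$ with squared norm
$\sum_n(1+n^2)e^{\rho|n|}|\hat f_n|^2$. It is an algebra. For functions of $r$ with values in
$\mathbb C^2\otimes\cH$ we write $\|\cdot\|$ for the $L^2$ norm and define
\begin{equation}\label{X}
\|a\|_{X_s}^2=\la^2\|a\|^2+\|\pa_ra\|^2.
\end{equation}

\begin{lemma}\label{lm2}
Let $A>c$. There is $\beta\in\,]0,1]$ such that, for small $\nu$, equation (\ref{model}) has
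a real solution on $[s_0,\infty[$ with
\begin{equation}\label{wbound}
\|e^{\tau(c+\kappa(D))}a\|_{X_s}\le1,\qquad\kappa(\xi)=\min(\beta|\xi|/\nu,\,A).
\end{equation}
\end{lemma}
\textbf{Proof:} The function $\kappa$ is even and subadditive. Hence, for a multiplier
$q(r,\sigma)$, Young's inequality bounds the norm of
$q_\kappa=e^{\tau\kappa(D)}qe^{-\tau\kappa(D)}$ on $L^2$ and on $X_s$ by a constant times
\[
[q]=\int e^{\tau\kappa(\xi)}(1+|\xi|/\la)\,\|\hat q(\xi)\|_\cH\,d\xi.
\]
The norm of $q_\kappa-q$ is bounded by the same integral with $e^{\tau\kappa}-1$ in place
of $e^{\tau\kappa}$. We use this in two cases.

(a) Let $q=f(\la r,\sigma)$ with $f\in Y_\rho$. We have $\tau\kappa(\xi)\le\beta|\xi|/\la$. For
$\beta\le\rho/4$ this gives $[q]\le C\|f\|_\rho$ and $\|q_\kappa-q\|\le C\beta\|f\|_\rho$.

(b) Let $q=f(r/s,\sigma)$, with $f$ compactly supported and of Gevrey class $2$ with values
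in $\cH$. Then $\|\hat f(\zeta)\|_\cH\le Ce^{-|\zeta|^{1/2}/C}$. Since $\la s\ge\tau^2$,
\[
\tau\kappa(\zeta/s)\le\min(|\zeta|\tau^{-2},A\tau)\le A^{2/3}|\zeta|^{1/3},
\]
and so $[q]\le C$.

Put $\tilde a=e^{\tau(c+\kappa(D))}a$ and $M=(F^{(2)})'(\Psi_0(\theta,y))$. Equation
(\ref{model}) becomes
\begin{equation}\label{lin}
\pa_s\tilde a=i\omega\tilde a+\la^2\Big((2i\omega)^{-1}M(\tilde a+\bar{\tilde a})
+\tfrac13(c+\kappa(D))\tilde a+\mathcal B\tilde a\Big)+(2i\omega)^{-1}\tilde G,
\end{equation}
where $\tilde G=e^{\tau(c+\kappa(D))}\big(F(\varphi^0+w)-F(\varphi^0)-F'(\varphi^0)w-\chi_0R^0\big)$
and $\mathcal B$ collects the remaining linear terms.

By (a) and (\ref{app1}), the potential contributes at most $C(\beta+\nu+\ep)$ to the norm of
$\mathcal B$ on $X_s$. The coefficients of $\mathcal K$ are of type (b), multiplied by $s^{-1}$ or
$s^{-2}$. For the first order part of $\mathcal K$ we write $\omega=\m+(\omega-\m)$ in $\pa_sw$ and use
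\[
\|\omega^{-1}f\|_{X_s}\le\min(\|f\|,\|f\|_{X_s}),\qquad\|(\omega-\m)a\|\le\|\pa_ra\|.
\]
This gives a bound $Cs^{-1}=C\la^2\ep$. The tangential part is bounded by
$Cs^{-2}\tau^3\le C\la^2\ep$. Thus $\|\mathcal B\|\le C(\beta+\nu)+o(1)$.

For $\beta$ and $\nu$ small, Theorem \ref{thL} below applies. The propagator $U(s,s')$ of
(\ref{lin}) is therefore bounded from $X_{s'}$ to $X_s$, uniformly for $s_0\le s\le s'$. We have
$\int e^{\tau\kappa}\|\hat w\|_\cH d\xi\le C\la^{-1/2}e^{-c\tau}\|\tilde a\|_{X_s}$. With
(\ref{app1}), (a) and (b), it follows that on the unit ball of $X_s$ the map
$\tilde a\mapsto\tilde G\in L^2$ has bound and Lipschitz constant $O(s^Ce^{-c\tau})$. For
large $s_0$ the map $\tilde a\mapsto-\int_s^\infty U(s,s')(2i\omega)^{-1}\tilde G(s')\,ds'$ is
then a contraction of the set $\sup_{s\ge s_0}\|\tilde a\|_{X_s}\le1$. \qed

\begin{lemma}\label{lm3}
If $\nu$ is small enough, depending on $A$, the solution of Lemma \ref{lm2} satisfies
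\begin{equation}\label{tail}
\iint_{|r|\ge\delta s/2}\big(|w|^2+|\pa_sw|^2+|\pa_rw|^2\big)\,dr\,d\sigma\le Ce^{-2A\tau}.
\end{equation}
\end{lemma}
\textbf{Proof:} In this proof norms are those of $L^2(dr\,d\sigma)$. Choose a smooth even
function $g$ with $c/2\le g\le A$ and $|zg'(z)|\le g(z)/4$, such that $g(0)=c/2$ and $g(z)=A$
for $|z|\ge\delta/2$. This is possible by letting $\log g$ increase slowly with $\log|z|$.
Put $C_g=\sup|g'|$. For $L>0$ let
\[
\psi=\min\big(\tau g(r/s),\,L+c\tau/2\big),\qquad
\mathcal E=\tfrac12\iint e^{2\psi}\big(|\pa_sw|^2+|\pa_rw|^2+|\m w|^2\big).
\]
We have $\pa_s(\tau g(r/s))=\la^2(g/3-zg')$, where $z=r/s$. So, uniformly in $L$,
\[
\pa_s\psi\ge c\la^2/24,\qquad|\pa_r\psi|\le C_g\la^2,\qquad
0\le\psi\le\min(A\tau,\ c\tau/2+C_g\la|y|).
\]
By (\ref{wbound}), $\mathcal E\to0$ as $s\to\infty$. With $G=(\pa_s^2-\pa_r^2+\m^2)w$, the energy
identity gives
\begin{equation}\label{en}
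\mathcal E'\ge\frac c{12}\la^2\mathcal E
-\|e^\psi\pa_sw\|\big(2C_g\la^2\|e^\psi\pa_rw\|+\|e^\psi G\|\big).
\end{equation}

We first estimate $G$. The term $\mathcal Kw$ and the terms which are non-linear in $w$
contribute $o(\la^2)\mathcal E^{1/2}$ to $\|e^\psi G\|$. The terms $F'(\varphi^0)w$ and
$\chi_0R^0$ carry a factor $e^{-\rho|y|}$, and $e^{\psi-\rho|y|}\le e^{c\tau/2}$. They contribute
$O(s^Ce^{-c\tau/2})$.

Next we split $\pa_rw$ at a small frequency $\Lambda$. The operator $\pa_r\chi(D/\Lambda)$ has
the kernel $\Lambda^2K(\Lambda r)$, where $|K(r)|\le Ce^{-|r|^{1/2}/C}$. After conjugation by $e^\psi$
its norm is at most
\[
\Lambda\int|K(r)|\exp\big(\min(C_g\la^2|r|/\Lambda,\,A\tau)\big)\,dr.
\]
The exponent tends to zero for each $r$. It is also at most $C_\Lambda|r|^{1/3}$, because
$\la\tau\le1$. So the norm is at most $2\Lambda\|K\|_{L^1}$ for large $s$. If
$\nu\le\beta\Lambda/A$, then (\ref{wbound}) gives $\|(1-\chi(D/\Lambda))\pa_rw\|\le Ce^{-(A+c)\tau}$.
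Altogether
\[
\|e^\psi\pa_rw\|\le2\Lambda\|K\|_{L^1}\|e^\psi w\|+Ce^{-c\tau}.
\]
We fix $\Lambda$ so that $4C_g\Lambda\|K\|_{L^1}\le c/24$, and then restrict $\nu$. Now (\ref{en})
gives $\mathcal E'\ge-O(s^Ce^{-c\tau/2})\mathcal E^{1/2}$. Integration from infinity shows that
$\mathcal E\le1$ for large $s$, uniformly in $L$. Let $L\to\infty$. \qed

\medskip\noindent
\textbf{Proof of Theorem \ref{th1}:} Let $\varphi^1=\chi_1(\varphi^0+w)$, extended by zero and
summed over the components of $\Gamma$. We write $\la_t$ and $\tau_t$ for the functions in
(\ref{var}) evaluated at $s=t$. By (\ref{app1}) and (\ref{wbound}),
$|F'(\varphi^1)|\le C_1\la_t^2$ for large $t$. The constant $C_1$ depends neither on $\nu$ nor
on $A$. Put $A_0=12C_1$.

By (\ref{box}) and (\ref{model}), the error $R^1=(\square+\m^2)\varphi^1-F(\varphi^1)$ equals
\[
[\square,\chi_1](\varphi^0+w)+\big(\chi_1F(\varphi^0+w)-F(\varphi^1)\big)
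-\chi_1(J^{-1}\pa_\sigma)^2(1-\Pi_s)w.
\]
The first two terms are supported in $|r|\ge\delta s/2$ and contain no derivative in $\sigma$.
On that set $|y|\ge\delta\tau^2/2$, so they are $O(e^{-A\tau})$ in $L^2(dr\,d\sigma)$ by
(\ref{app2}) and (\ref{tail}). The last term is $O(e^{-\rho\tau^{3/2}/4})$, since $w$ takes
values in $\cH$. As $s$ is comparable to $t$, we can fix $A$, depending only on $A_0$, $c$ and
$\Gamma$, so that for large $t$
\[
\int_t^\infty\|R^1(t')\|_{L^2(\R^2)}\,dt'\le e^{-(A_0+1)\tau_t}.
\]
Then we fix $\nu_0$ according to the lemmas.

We solve $(\square+\m^2)w^1=F(\varphi^1+w^1)-F(\varphi^1)-R^1$ by Duhamel's formula from
$t=\infty$, in the set where the free energy norm of $w^1$ is at most $e^{-A_0\tau_t}$. The
linear term has Lipschitz constant at most $1/4$, because
\[
\int_t^\infty C_1\la_{t'}^2e^{-A_0\tau_{t'}}dt'=\tfrac14e^{-A_0\tau_t}.
\]
The higher powers of $w^1$ are negligible for large $t_0$, by the embeddings
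$H^1(\R^2)\subset L^p$, $2\le p<\infty$. So there is a fixed point, and $\varphi=\varphi^1+w^1$
solves (\ref{kg}) for $t\ge t_0$.

It remains to prove regularity and decay in $x$. Let $\varphi^2=\chi_1\varphi^0$ and
$v=\varphi-\varphi^2=\chi_1w+w^1$. By (\ref{app1}), (\ref{app2}) and interpolation, the error
$R^2$ of $\varphi^2$ is $O(t^{-\infty})$ together with all its derivatives. It is supported in
$|x|<t$. We have
\[
(\square+\m^2)v=F(\varphi^2+v)-F(\varphi^2)-R^2.
\]
Both $v$, in $H^1$, and the right hand side, in $L^2$, are $O(t^{-\infty})$ on the slabs
$[t,t+1]\times\R^2$. So $v$ is given by Duhamel's formula from infinity, and
$\|v(t)\|_{H^1}=O(t^{-\infty})$. That formula gains one derivative. Products of $H^1$
functions belong to $H^{1/2}$, and $H^p(\R^2)$ is an algebra for $p>1$. By induction all
derivatives of $v$ are $O(t^{-\infty})$ in $L^2$. With (\ref{app2}) this proves (\ref{main}).

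For $T\ge t$ consider the region $t\le t'\le T$, $|x|\ge2T-t'$. There
$(\square+\m^2)v=F(v)$, and $\|v(t')\|_{L^\infty}$ is integrable. The energy inequality in this
region shows that the energy of $v(t)$ in $|x|\ge2T$ is $O(T^{-\infty})$. Interpolation gives
$\varphi\in C^\infty([t_0,\infty[\,,S)$.

Finally let $F$ be a gradient. For large $t$ the norm of $(\varphi,\pa_t\varphi)$ in
$H^1\times L^2$ is at most $C\sqrt\nu$. If $\nu_0$ is small, conservation of energy and the
Sobolev inequality keep this norm small at all earlier times. The solution is then global,
and it remains in $S$ by the standard persistence of regularity and weights. \qed

\medskip\noindent
\textbf{Proof of Theorem \ref{th2}:} By (\ref{main}) we may replace $\varphi$ by
$\varphi^\Gamma$. On a plane $t=\mathrm{const}$ we have $s=(t-r\nn^0)/u^0$ and
$dx=J\,dr\,d\sigma/u^0$. Since $\la^3s=\nu$, the upper bounds in (i) follow.

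The gradient of $s$ is $u$. To leading order, the two densities in (ii) are therefore
\[
4\la^4\sum_jQ_j^2\cos^2j\theta\quad\text{and}\quad
2\la^4\sum_jj^2Q_j^2\big((2(u^0)^2-1)\sin^2j\theta+\cos^2j\theta\big).
\]
At a maximum of $u^0$ on a component of $\Gamma$ we have $(\nn^0)^2=(u^0)^2-1>0$. By
analyticity, $\nn^0\ne0$ for almost every $\sigma$. For such $\sigma$ the phase $\theta$ is, for
bounded $y$ and up to $o(1)$, an affine function of $y$ whose slope tends to infinity. By
the Riemann-Lebesgue lemma we may replace $\cos^2$ and $\sin^2$ by $1/2$. Dominated
convergence gives (ii). A fixed part of the $L^2$ norm is carried by a set of area
$O(t^{4/3})$, which gives the lower bound in (i).

For (iii), let $E_n$ be the set of $x$ such that $x/t_n$ is within $t_n^{-1/3}$ of the curve
of velocities, with the $I$ discs removed. The area of $E_n/t_n$ tends to zero, so
$\|f_n\|_{L^2(E_n)}\to0$. The limit measure in (ii) has no atoms, so
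$\|\varphi(t_n)\|_{L^2(E_n)}$ has a positive limit. This is a contradiction. \qed

\section{The linear K-G equation near the profile}\label{linear}
In this section we prove the linear estimate used in Lemma \ref{lm2}. We use the real
scalar product $\langle f,g\rangle=\Re\int f\cdot\bar g$. The linearization of (\ref{Q}) is the
symmetric real-linear operator $\cL=\m^2-\pa_y^2-\cN'(Q)$, where
$\cN'(Q)b=(Q_2\bar b_1+Q_1b_2,\,Q_1b_1)$. For real $U,V$,
\[
\cL(U+iV)=L_+U+iL_-V,\qquad
L_\pm=\m^2-\pa_y^2-\begin{pmatrix}\pm Q_2&Q_1\\Q_1&0\end{pmatrix}.
\]
With $S=Q+\frac12yQ'$, direct computation gives
\begin{equation}\label{ker}
\begin{gathered}
L_+Q'=0,\quad L_-\m Q=0,\quad L_+S=-\m^2Q,\quad L_-(y\m Q)=-2\m Q',\\
\langle S,\m^2Q\rangle=\tfrac34\|\m Q\|_{L^2}^2,\qquad
\langle Q',y\m^2Q\rangle=-\tfrac12\|\m Q\|_{L^2}^2.
\end{gathered}
\end{equation}
The profile $Q$ is well known; see \cite{Lo} for its uniqueness. We prove the facts that
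we need. The comparison argument is modelled on the one for the Hartree equation in \cite{Le}.

\begin{lemma}\label{lmQ}
Equation (\ref{Q}) has an even solution with positive components, which is holomorphic and
$O(e^{-|\Re y|/2})$ in a strip. The kernel of $\cL$ is spanned by $Q'$ and $i\m Q$. For some
$C_0$ and all $b\in H^1(\R,\mathbb C^2)$,
\begin{equation}\label{coer}
\langle\cL b,b\rangle+C_0\langle b,\m^2Q\rangle^2\ge C_0^{-1}\,\mathrm{dist}_{H^1}(b,\ker\cL)^2.
\end{equation}
\end{lemma}
\textbf{Proof:} Minimize $\int|U'|^2+|\m U|^2$ under the constraint $\int U_1^2U_2=1$. By
rearrangement we may restrict to non-negative, even, non-increasing components. Such
functions, if bounded in $H^1$, form a relatively compact set in $L^3$. So a minimizer exists.
A multiple $Q$ of it solves (\ref{Q}), and $L_+\ge0$ on a subspace of codimension one. The
formula $Q=(\m^2-\pa_y^2)^{-1}\cN(Q)$ shows that $Q_j>0$ and that
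\[
Q_j''(0)=\int_0^\infty e^{-jy}\,\pa_y\cN_j(Q)\,dy<0.
\]
The origin is a hyperbolic equilibrium of (\ref{Q}), so $Q$ and $Q'$ are $O(e^{-|y|/2})$.
Solving (\ref{Q}) in complex discs of a fixed radius gives the extension to a strip.

For $V=(g_1Q_1,2g_2Q_2)$ we have
\[
\langle L_-V,V\rangle=\int Q_1^2g_1'^2+4Q_2^2g_2'^2+2Q_1^2Q_2(g_1-g_2)^2.
\]
So $L_-\ge0$, with kernel spanned by $\m Q$. Let now $L_+f=0$, with $f\in L^2$ even or odd. Then
\begin{equation}\label{cmp}
\big(Q_1^2(f_1/Q_1)'\big)'=-Q_1^2f_2,\qquad f_2''=4f_2-Q_1f_1.
\end{equation}
Suppose that $f\ne0$ is even. The Wronskian $f\cdot Q''-f'\cdot Q'$ vanishes, so
$f(0)\cdot Q''(0)=0$, and we may assume $f_1(0)>0>f_2(0)$. If $f$ is odd and not a multiple of
$Q'$, we subtract such a multiple and may assume $f_1'(0)=0>f_2'(0)$. In both cases
$f_1>0>f_2$ for small $y>0$. As long as these inequalities hold, (\ref{cmp}) shows that
$f_1/Q_1$ increases and $f_2$ decreases. Hence they hold for all $y>0$, and $f_2\notin L^2$. So
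the kernel of $L_+$ is spanned by $Q'$.

By (\ref{ker}), $\langle L_+S,S\rangle<0$. Since $L_+$ has at most one negative eigenvalue, its
form is non-negative on $\{U:\langle U,\m^2Q\rangle=0\}$, the $L_+$-orthogonal complement of
$S$. There it vanishes only on $\ker L_+$. The forms of $L_\pm$ are compact perturbations of
the $H^1$ norm, so they are coercive modulo the kernels on this subspace and on $H^1$
respectively. Splitting off the component of $U$ along $S$ gives (\ref{coer}). \qed

\begin{theorem}\label{thL}
For every $c>0$ there are $\gamma_0>0$ and $C$ with the following property. Let $0<\nu\le1$,
and let $\kappa$ be a bounded even function with $0\le\kappa(\xi)\le|\xi|/\nu$. Let
$\mathcal B(s)$ be a measurable family of real-linear operators of norm at most $\gamma_0$ on $X_s$.
Then, for $s_0$ large, the solutions of (\ref{lin}) with $\tilde G=0$ satisfy
\[
\|\tilde a(s)\|_{X_s}\le C\|\tilde a(s')\|_{X_{s'}},\qquad s_0\le s\le s'.
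\]
\end{theorem}
\textbf{Proof:} The propagator exists, since the equation is a bounded perturbation of
$\pa_s\tilde a=i\omega\tilde a$. Only $\mathcal B$ acts on the variable $\sigma$. We write the
quadratic forms below for $\mathbb C^2$-valued functions; they are to be summed over an
orthonormal basis of $\cH$. We drop the tilde.

We first remove the non-resonant terms. We have
\[
M_{jj'}=\sum_{l=\pm1,\pm2}q_{jj'l}(y)e^{il\theta},\qquad
q_{jj'l}=\pa_{j'}\pa_{|l|}F_j(0)\,Q_{|l|}.
\]
Put $a^+=a$ and $a^-=\bar a$. Call the term $q_{jj'l}e^{il\theta}a_{j'}^\iota$ resonant if
$\iota j'+l=j$. For the other terms the symbol $d=\iota\omega_{j'}+l-\omega_j$ satisfies
$|d|\ge1$. Indeed, for $\iota=+$ this follows from $0<\omega_2-\omega_1\le1$, and for $\iota=-$
from $d\le l-j-j'\le-1$. Summing over the non-resonant terms, define
\[
(\mathcal Ta)_j=\la^2\sum e^{il\theta}q_{jj'l}(\la r)\,(2\omega_jd)^{-1}a_{j'}^\iota,\qquad
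b=e^{-i\m\theta}(a+\mathcal Ta).
\]
The operator $\mathcal T$ is $O(\la^2)$ on $X_s$. The commutators of $q_{jj'l}(\la r)$ with $\omega_j$ and
$\omega_j^{-1}$ are $O(\la)$ on $X_s$, because these symbols are Lipschitz. Also
$\theta'(s)=1-\la^2/2$, and $\pa_sa-i\omega a=O(\la^2)a$. So $(\pa_s-i\omega)\mathcal Ta$ cancels
the non-resonant terms up to $O(\la^3)a$. The three resonant terms add up to $\cN'(Q)$. We obtain
\begin{equation}\label{nf}
\pa_sb=i(2\omega)^{-1}\cL_sb+\la^2\big(\tfrac13(c+\kappa(D))b+\mathcal B'b\big),\qquad
\|\mathcal B'\|\le\gamma_0+o(1),
\end{equation}
where
\[
\cL_s=\cL_s^0+(\omega-\m)^2+\la^2\m(\omega-\m),\qquad
\cL_s^0=-\pa_r^2+\la^2\big(\m^2-\cN'(Q(\la r))\big).
\]
Here we used $2\omega(\omega-\m)=D^2+(\omega-\m)^2$. Note that $0\le\cL_s-\cL_s^0\le CD^2$.

The substitution $b(r)=\la^{-1/2}f(\la r)$ identifies $X_s$ with $H^1$ and the form of $\cL_s^0$
with that of $\cL$. Let $\mu(b)=\langle f,\m^2Q\rangle$ and $\Delta(b)=\mathrm{dist}_{H^1}(f,\ker\cL)$.
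For $0<\gamma\le1$ put
\[
I(b)=\langle\cL_sb,b\rangle+C_0\mu(b)^2+\gamma^2\la^2\langle\omega b,b\rangle.
\]
By (\ref{coer}), with $C$ independent of $\gamma$,
\[
C^{-1}\big(\Delta(b)^2+\gamma^2\|b\|_{X_s}^2\big)\le I(b)\le C\|b\|_{X_s}^2.
\]
We differentiate $I$ along (\ref{nf}), which is justified by regularization. The explicit
dependence on $s$ contributes $O(1/s)\|b\|_{X_s}^2=o(\la^2)\|b\|_{X_s}^2$.

The term $i(2\omega)^{-1}\cL_sb$ contributes nothing to the derivative of $\langle\cL_sb,b\rangle$. It
contributes $O(\la^4)\|b\|_{X_s}$ to that of $\mu$, since $\cL(i\m Q)=0$ and $\omega=\m+O(D^2)$. To
the derivative of the last term of $I$ it contributes
\[
\gamma^2\la^2\langle i\cL_sb,b\rangle=\gamma^2\la^2\langle i\cL_s^0b,b\rangle
=O\big(\gamma^2\la^2\Delta(b)\|b\|_{X_s}\big)=O(\gamma\la^2)I.
\]
The term with $c$ contributes $\frac23c\la^2I$. The term with $\kappa(D)$ contributes a
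non-negative amount to those parts of $I$ which are Fourier multipliers. To the potential
and to $\mu^2$ it contributes $O(\la^2\ep)\|b\|_{X_s}^2$, because
$\la\|\kappa(D)b\|\le\ep\|\pa_rb\|$. Therefore
\[
\frac{dI}{ds}\ge\la^2\Big(\tfrac23c-C\gamma-C\gamma^{-2}(\gamma_0+o(1))\Big)I.
\]
We choose $\gamma$, then $\gamma_0$, then $s_0$, so that the right hand side is non-negative. \qed

\section{The approximate solution}\label{formal}
It remains to prove Lemma \ref{lm1}. Fix $0<\rho_0\le1/12$ so that $Q$ and $k$ are
holomorphic, with the bounds stated above, in strips of half-width $4\rho_0$. Put
$\mathcal Y=\bigcap_{\rho<3\rho_0}Y_\rho$. The real and imaginary parts of a complex amplitude are
continued separately to complex arguments. Scalar products in $y$ are then holomorphic in $\sigma$.

Let $e$ be one of the vectors $Q'$ and $i\m Q$, and let $e^*$ be $-\frac i2y\m Q$ or $S$ respectively.
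By (\ref{ker}), $\cL e^*=i\m e$, and the two functionals $\langle\cdot,i\m e^*\rangle$ separate the
points of $\ker\cL$.

\begin{lemma}\label{lmY}
Let $\rho_0\le\rho<3\rho_0$ and let $f\in Y_\rho$ be orthogonal to $\ker\cL$ for each $\sigma$. Then
$\cL b=f$ has solutions in $Y_\rho$, and they satisfy
\[
\|b\|_\rho\le C\Big(\|f\|_\rho+\sum_e\sup_{|\Im\sigma|<\rho}|\langle b,i\m e^*\rangle|\Big).
\]
\end{lemma}
\textbf{Proof:} For real $y$ the Fredholm alternative gives existence and the bound in $H^1$.
The formula $b=(\m^2-\pa_y^2)^{-1}(f+\cN'(Q)b)$ then bounds $e^{\rho|y|}(|b|+|b'|)$. We continue
$b$ along vertical segments by the linear differential equation and apply Gr\"onwall's
lemma. \qed

\medskip
For $\varphi=\la^2\Psi(\ep,\theta,y,\sigma)$, the derivative $\pa_s$ acts on $\Psi$ as $\pa_\theta-\la^2T$, where
\[
T=\tfrac12\pa_\theta+\tfrac13\ep(\ep\pa_\ep+y\pa_y+2).
\]
Let $h=s/J=(1+\nu k\ep^2y)^{-1}$ and $F_\la(\Psi)=\la^{-4}F(\la^2\Psi)$. By (\ref{box}),
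\begin{gather}
\la^{-2}\big((\square+\m^2)\varphi-F(\varphi)\big)
=(\pa_\theta^2+\m^2)\Psi+\la^2\big(\cM\Psi-F_\la(\Psi)\big),\label{prof}\\
\cM=-2T\pa_\theta-\pa_y^2+T\la^2T+\ep h(\pa_\theta-\la^2T-\la k\pa_y)
-\la^2\ep^2(h\pa_\sigma)^2.\label{M}
\end{gather}
We regard this as an operator on formal power series in $\ep$, with $\la=\nu\ep$, whose
coefficients are trigonometric polynomials in $\theta$. For those, $\|\cdot\|_\rho$ denotes the
sum of the norms of the Fourier coefficients. We put $\cD=\ep^2\pa_\ep$.

\begin{theorem}\label{thF}
There are a real analytic function $\vartheta_1(\sigma)$ and a real formal series
$\Xi=\sum_{n\ge0}\ep^n\Xi_n(\Theta,z,\sigma)$ such that (\ref{prof}) vanishes for
\[
\Psi=\Psi_0(\Theta,z)+\ep^2\Xi,\qquad
\Theta=\theta-\tfrac16\ep y^2+\ep\vartheta_1(\sigma),\qquad z=y-\eta_0(\sigma).
\]
The function $\Xi_n$ has degree at most $n+4$ in $\Theta$ and coefficients in $\mathcal Y$. With $C$ and
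$K$ independent of $\nu\in\,]0,1]$,
\begin{equation}\label{gev}
\|\Xi_n\|_{\rho_0}\le C(Kn)^n,\qquad n\ge1.
\end{equation}
\end{theorem}
\textbf{Proof:} \emph{Reduction.} We first take $\theta-\ep y^2/6$ as the new angle and still call
it $\theta$. This replaces $\pa_y$ by $\pa_y-\frac13\ep y\pa_\theta$ and $\ep\pa_\ep$ by
$\ep\pa_\ep-\frac16\ep y^2\pa_\theta$. We find
\begin{equation}\label{M2}
\cM=-\pa_\theta^2-\pa_y^2-\tfrac23\cD\pa_\theta
+\ep^2\big((\tfrac29y^2+\tfrac14\nu^2)\pa_\theta^2-\nu k\pa_y\big)+O(\ep^3).
\end{equation}
Here and below, $O(\ep^3)$ stands for $\ep^3$ times a formal series of differential
expressions in $\pa_\theta,\pa_y,\pa_\sigma,\ep\pa_\ep$, with coefficients polynomial in $y$.

Let $\pi$ project the $j$-th component on the harmonics $\pm j$, and let $\pi^\perp=1-\pi$. The
equation to be solved splits into
\begin{equation}\label{split}
\pi^\perp\Psi=-\la^2(\pa_\theta^2+\m^2)^{-1}\pi^\perp\big(\cM\Psi-F_\la(\Psi)\big),\qquad
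\pi\big(\cM\Psi-F_\la(\Psi)\big)=0.
\end{equation}
Write $\pi\Psi=e^{i\m\theta}B+e^{-i\m\theta}\bar B$. By iteration, the first equation determines
$\pi^\perp\Psi=O(\ep^2)$ in terms of $B$. The iteration also shows that the coefficient of $\ep^n$ in
$\ep^2\Psi$ has degree at most $n$ in $\theta$. The second equation becomes
\begin{equation}\label{red}
(\m^2-\pa_y^2)B-\cN(B)-\tfrac{2i}3\m\cD B+\ep^2\big(G(B)-\tfrac29\m^2y^2B\big)+O(\ep^3)=0.
\end{equation}
Here $G(B)$ is the sum of $-\nu k\pa_yB$ and of a polynomial in $B,\bar B$ with constant real
coefficients. The operator (\ref{prof}) commutes with translations in $\theta$ and with
$(\ep,\theta)\mapsto(-\ep,-\theta)$. So the left hand side of (\ref{red}) commutes with
$B\mapsto e^{i\m\alpha}B$ for constant $\alpha$. It also preserves the series whose even
coefficients are real and whose odd coefficients are imaginary.

\emph{Formal solution.} We look for
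\[
B=e^{i\m(\vartheta+pz)}Z(\ep,z,\sigma),\qquad z=y-\eta,\qquad p=\tfrac13\cD\eta.
\]
Here $\vartheta=\sum\ep^n\vartheta_n(\sigma)$ is a real odd series, $\eta=\sum\ep^n\eta_n(\sigma)$ is a real
even series, and $Z=Q+\sum_{n\ge2\ \mathrm{even}}(\ep^nP_n+i\ep^{n+1}P_{n+1})$ with $P_n$ real.
Equation (\ref{red}) becomes
\begin{multline*}
(\m^2-\pa_z^2)Z-\cN(Z)-\tfrac{2i}3\m\cD Z\\
+\m^2\big(\tfrac23\cD\vartheta+\tfrac29z\cD^2\eta-p^2-\tfrac29\ep^2(z+\eta)^2\big)Z
+\ep^2G(Z)+O(\ep^3)=0.
\end{multline*}
The coefficient of $\ep^n$ in the remainder involves only coefficients of $Z,\vartheta,\eta$ of order
at most $n-3$. The equation holds at the orders $0$ and $1$. For even $n\ge2$ the orders $n$ and
$n+1$ read
\begin{align}
L_+P_n+\tfrac23(n-1)\vartheta_{n-1}\m^2Q+\tfrac29n(n-3)\eta_{n-2}\,z\m^2Q
&=f_n+\alpha_n(\sigma)\m^2Q,\label{even}\\
L_-P_{n+1}-\tfrac23n\,\m P_n&=f_{n+1}.\label{odd}
\end{align}
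The unknowns of this step are $\eta_{n-2},\vartheta_{n-1},P_n,P_{n+1}$. The term $f_n$ is determined
by the previous steps. Because $Z$ has no term of order one, $\alpha_n$ and $f_{n+1}$ depend only
on the previous steps and on $\eta_{n-2}$.

Since $n(n-3)\ne0$, by (\ref{ker}) one choice of $\eta_{n-2}$ makes (\ref{even}) solvable. For $n=2$,
$f_2$ is the sum of $\nu kQ'$ and an even function, which gives the value of $\eta_0$ in (\ref{state}).
Lemma \ref{lmY} yields $P_n=P_n^0+\frac23(n-1)\vartheta_{n-1}S$, with $P_n^0$ independent of
$\vartheta_{n-1}$. Since $\langle S,\m^2Q\rangle\ne0$, one choice of $\vartheta_{n-1}$ makes (\ref{odd}) solvable.
All coefficients so obtained are polynomials in $\nu$ and holomorphic for $|\Im\sigma|<3\rho_0$, and
$P_n\in\mathcal Y$. We keep $\eta_0$ and $\ep\vartheta_1$ in the variables $z$ and $\Theta$, and expand in the
other terms of $\eta$, $\vartheta$ and $p$. This gives a solution of the stated form.

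\emph{Growth of the coefficients.} Fix an integer $N\ge1$ and a large $K$. For a series $W$ put
\[
|W|=\sum_{n=0}^N(KN)^{-n}\|W_n\|_{\rho_n},\qquad\rho_n=\rho_0(2-n/N).
\]
This seminorm is submultiplicative. By Cauchy's inequalities the operators $\ep$, $\ep z$,
$\ep\pa_z$, $\ep\pa_\sigma$ and $\cD$ have norm at most $C/K$, uniformly in $N$. So multiplication by
$h$ is bounded for large $K$. Call \emph{tame} any fixed product of these six operators and of
analytic functions of $\sigma$.

In the variables $(\Theta,z)$ we have $\cM=-\pa_\Theta^2-\pa_z^2-\frac23\cD\pa_\Theta+\cM'$. Inspection of
(\ref{M}) and (\ref{M2}) shows that $\cM'$ is a finite sum of monomials
\[
\ep^{n_1}f(\sigma)h^{n_2}z^{a_1}\pa_z^{a_2}\pa_\sigma^{a_3}(\ep\pa_\ep)^{a_4}\pa_\Theta^{a_5},
\]
with $a_1+a_2+a_3+a_4\le n_1$, $a_3+a_4\le n_1-2$ and $a_5\le2$. Commuting factors, we can thus
write $\cM'$ as a finite sum of operators $\ep^2z^a\pa_z^{a'}\mathcal O\pa_\Theta^{a_5}$, with
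$a+a'\le2$ and $\mathcal O$ tame.

Call a series \emph{admissible} if it is a finite sum of terms $\ep^2z^a\pa_z^{a'}W$, with $a+a'\le2$ and
$|W|\le\wp(|\Xi|)$. Here the number of terms and the polynomial $\wp$ do not depend on $N$, $K$ or $\nu$.
An admissible series has seminorm at most $CK^{-2}\wp(|\Xi|)$. By Leibniz's rule it remains
admissible after multiplication by a component of $\Psi_0$.

The operator $(\pa_\Theta^2+\m^2)^{-1}\pi^\perp$ absorbs two derivatives in $\Theta$. So the first
equation of (\ref{split}) shows that $\pi^\perp(\Xi-\Xi_0)$ is admissible. We insert this in the second
equation, divide by $\ep^2$, and let $b=\sum\ep^nb_n$ be the amplitude of $\pi\Xi$. We obtain
\begin{equation}\label{rec}
\cL b_n-\tfrac{2i}3(n+1)\m b_{n-1}=H_n,\qquad n\ge2,
\end{equation}
with an admissible series $H$. Pairing (\ref{rec}) at order $n+2$ with $e$, and at order $n+1$ with
$e^*$, gives
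\begin{align*}
\tfrac23(n+3)\langle b_{n+1},i\m e\rangle&=\langle H_{n+2},e\rangle,\\
\langle b_{n+1},i\m e\rangle+\tfrac23(n+2)\langle b_n,i\m e^*\rangle&=\langle H_{n+1},e^*\rangle.
\end{align*}
On the right we move the operators $z^a\pa_z^{a'}$ to $e$ and $e^*$. For $2\le n\le N$, Lemma \ref{lmY}
then gives, with a sum over the terms of $H$,
\[
\|b_n\|_{\rho_n}\le C\Big(n\|b_{n-1}\|_{\rho_{n-1}}+\|H_n\|_{\rho_n}
+\sum\big(n^{-1}\|W_{n-1}\|_{\rho_{n-1}}+n^{-2}\|W_n\|_{\rho_n}\big)\Big).
\]
We multiply by $(KN)^{-n}$ and sum over $n_0\le n\le N$. The orders $1\le n<n_0$ contribute at
most $C_{n_0}/K$ to $|\Xi|$. With a new $\wp$ we get
\[
|\Xi|\le\|\Xi_0\|_{2\rho_0}+C_{n_0}K^{-1}+(K^{-1}+n_0^{-2})\,\wp(|\Xi|).
\]
The left hand side is continuous in $K$ and tends to $\|\Xi_0\|_{2\rho_0}$ as $K\to\infty$. Choose $n_0$
and then $K_1$ large. By continuity, $|\Xi|\le\|\Xi_0\|_{2\rho_0}+1$ for $K\ge K_1$, uniformly in $N$ and
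$\nu$. The term $n=N$ gives (\ref{gev}). \qed

\medskip\noindent
\textbf{Proof of Lemma \ref{lm1}:} For a small $c_1$ with $2Kc_1\le e^{-2}$, define
\[
\varphi^0=\la^2\Big(\Psi_0(\Theta,z)+\sum_{n\ge0}\chi(n\ep/c_1)\,\ep^{n+2}\,\Xi_n(\Theta,z,\sigma)\Big).
\]
Only the terms with $n\le2c_1\tau$ occur, and for them $\ep^n\|\Xi_n\|_{\rho_0}\le Ce^{-2n}$ by (\ref{gev}).
Derivatives cost only powers of $n$ and of $y$. Since $\Theta-\theta=O(\ep(1+y^2))$, this gives
(\ref{app2}) for any $\rho\le\rho_0/4$.

Fix $s$, let $N=[c_1\tau]-1$, and let $\Psi^N$ be the series $\Psi$ truncated after $\Xi_N$. Evaluate the
right hand side of (\ref{prof}) at $\Psi^N$ and multiply by $h^{-3}$. The result is a polynomial in $\ep$,
with coefficients depending on $(\Theta,z,\sigma)$, and it is divisible by $\ep^N$. By (\ref{gev}) it is
bounded by $C$ in $Y_{\rho_0/2}$ on the complex disc $|\ep|\le1/(2KN)$. By Schwarz's lemma it is at
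most $C(2KN\ep)^N\le Ce^{-2N}$ at the actual value of $\ep$. The terms with $n>N$, including the
derivatives of the cut-offs, contribute $O(N^2e^{-2N})$. So $h^{-3}R^0$ is $O(e^{-c_1\tau})$ in
$Y_{\rho_0/2}$, as a trigonometric polynomial in $\Theta$ of degree at most $C(c_1\tau+1)$.

Finally we return to the variables $(\theta,y)$, with $\rho=\rho_0/4$. For small $\nu$ we have
$|\eta_0|\le C\nu\le\rho_0/8$ when $|\Im\sigma|<\rho$. If also $|\Im y|<\rho$, then
$|\Im\Theta|\le C\ep(1+|\Re y|)$. Each harmonic which occurs is therefore bounded by
$\exp\big(C(c_1+\ep)(1+|\Re y|)\big)$. If $c_1$ is small, independently of $\nu$, this factor is absorbed
by the decay in $z$. Both estimates in (\ref{app1}) follow, with $c=c_1/3$. \qed

\end{document}
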